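\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Or}{\mathrm{O}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\den}{\mathrm{den}}
\newcommand{\pf}{\mathrm{pf}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\fa}{\mathfrak{a}}
\DeclareMathOperator*{\Res}{Res}

\title{Optimal Mixing for Kneser Neighbors in Large Rank}
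\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kneser's method of neighbors turns the even unimodular lattices of rank $n$ into a connected graph, one for each prime $p$. We determine its distances and its mixing time as $n\to\infty$. For fixed $p$, two random lattices are at distance $\frac n4\log_p\frac{n}{2\pi e^{3/2}}+O(\log n)$, the random walk from almost every lattice has cutoff at this time, and the diameter has order $n\log n$. The spectral gap gives only $O(n^2\log n)$. More generally, the neighbors of \emph{any} type of a random lattice equidistribute once their number exceeds the power $1+o(1)$ of the mass of the genus, and this exponent is optimal. The main step is a proof of \emph{Sarnak's density hypothesis in the rank aspect} for these lattices. We use Arthur's multiplicity formula and the residues of a Siegel Eisenstein series.
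\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main Theorems}
Let $n=2r$ be a multiple of $8$, and let $X_n$ be the finite set of isometry classes of positive definite even unimodular lattices of rank $n$. Kneser \cite{Kn} showed that any class can be reached from any other by passing repeatedly to a neighboring lattice. We ask how many steps this takes when $n$ is large.

The \emph{mass} of $X_n$ and its natural probability measure are
\[
m_n=\sum_{L\in X_n}\frac1{|\Or(L)|},\qquad \mu(L)=\frac1{m_n|\Or(L)|}.
\]
Random lattices are always chosen according to $\mu$. Every class has a representative in the set $\calL_n$ of even unimodular lattices in one fixed rational quadratic space $V$.

\begin{defn}
Let $A$ be a finite abelian group generated by at most $r$ elements. Two lattices $L,L'\in\calL_n$ are \emph{$A$-neighbors} if $L/(L\cap L')\cong A$. We write $c(A)$ for the number of $A$-neighbors of $L$, which does not depend on $L$, and $P_A(L,\cdot)$ for the law on $X_n$ of a uniformly chosen $A$-neighbor.

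For a prime $p$ and $A=\Z/p$ we speak of \emph{$p$-neighbors} and write $P_p$. The \emph{neighbor graph} $K_n(p)$ has vertex set $X_n$, and two classes are adjacent if they contain $p$-neighbors. Its distance is denoted by $\dist_p$.
\end{defn}

The known results concern a fixed rank; see \cite{Vo} for a survey.

\begin{theorem}[Kneser, Schulze-Pillot, Hsia--J\"ochner, Chenevier; see \cite{Kn,HJ,Ch,Vo}]\label{thm:known}
Fix $n$. The graph $K_n(p)$ is connected for every $p$. As $p\to\infty$ we have $P_p(L,L')\to\mu(L')$, so $K_n(p)$ is complete for large $p$.
\end{theorem}

The graphs themselves are known only for $n\le24$. Borcherds found that $K_{24}(2)$ has diameter $5$, and Chenevier and Lannes proved that $K_{24}(p)$ is complete exactly when $p\ge47$; see \cite{CL}.

The quantitative forms of Theorem~\ref{thm:known} come from the spectral gap of $P_p$. Its second eigenvalue has order $1/p$ (see \cite{Ch} and Remark~\ref{rem:gap}), while $\log m_n\asymp n^2\log n$. So the gap can bound distances and mixing times only by $O(1+n^2\log_pn)$, and it gives completeness only for $p\ge n^{Cn^2}$. On the other hand, a lattice has about $p^{n-2}$ neighbors, so counting suggests that the truth is smaller by a factor of $n$. We prove that counting gives the right answer.

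Throughout, $n$ is sufficiently large and $\|\cdot\|$ is the total variation distance. Our main theorem treats all types of neighbors at once.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following hold for every $A$.
\begin{enumerate}
\item If $c(A)\ge m_n^{1+12(\log n)/n}$, then
\[
\sum_{L\in X_n}\mu(L)\,\|P_A(L,\cdot)-\mu\|\le n^{-n/30}.
\]
\item If $c(A)\ge m_n^{C}$, then $|P_A(L,L')/\mu(L')-1|\le n^{-n}$ for all $L,L'\in X_n$.
\end{enumerate}
\end{theorem}

No equidistribution is possible when $c(A)=o(m_n)$, so the exponent in (1) is asymptotically optimal. For the neighbor graph we obtain a more precise statement. Put
\[
c_0=2\pi e^{3/2},\qquad R=(n/c_0)^{n/4}.
\]

\begin{theorem}\label{thm:graph}
There is an absolute constant $C$ such that the following hold for every prime $p$, with
\[
t_\pm=\frac n4\log_p\frac n{c_0}\pm C\log_pn.
\]
\begin{enumerate}
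\item For $t\le t_-$ we have $\|P_p^t(L,\cdot)-\mu\|\ge1-n^{-n}$ for every $L$. For $t\ge t_+$ we have
\[
\sum_{L\in X_n}\mu(L)\,\|P_p^t(L,\cdot)-\mu\|\le2n^{-n/30}.
\]
\item Two independent random lattices satisfy $t_-<\dist_p(L,L')\le\lceil t_+\rceil$ with probability $1-O(n^{-n/30})$.
\item The diameter of $K_n(p)$, and the mixing time from the worst starting lattice, are both $\asymp1+n\log_pn$. The graph is complete if $p\ge n^{Cn}$, and is not complete if $p\le n^{-C}R$.
\end{enumerate}
\end{theorem}

At the other extreme from cyclic groups lie the groups $(\Z/q)^r$, which control denominators of rational isometries. Let $\den(L,L')$ be the least integer $q\ge1$ such that $L$ has a sublattice isometric to $qL'$.

\begin{theorem}\label{thm:den}
With probability $1-O(n^{-n/30})$, two independent random lattices satisfy
\[
\den(L,L')=\frac{n}{2\pi e^{3/2}}+O(\log^2n).
\]
\end{theorem}

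\begin{remark}
Like \cite{Ch,CL}, we use the endoscopic classification of Arthur \cite{Ar} and Ta\"ibi \cite{Ta}. The last results assumed in those works are supplied by the recent papers \cite{AGIKMS,HD}. We do not use the Ramanujan conjecture.
\end{remark}

\subsection{The counting bound}
The mass formula states that $m_n=\frac{|B_r|}{n}\prod_{j<r}\frac{|B_{2j}|}{4j}$. Since $|B_{2j}|/4j=(2j-1)!\,\zeta(2j)(2\pi)^{-2j}$, Stirling's formula gives, for every positive multiple $N$ of $8$,
\begin{equation}\label{eq:mass}
\log m_N=\frac{N^2}4\log\frac N{c_0}+O(N\log N).\qquad\text{In particular, } m_n=R^n\,n^{O(n)}.
\end{equation}
Every lattice has the automorphism $-1$, so
\begin{equation}\label{eq:count}
\mu(S)\le\frac{|S|}{2m_n}\qquad(S\subset X_n).
\end{equation}
All our lower bounds come from these two facts. For example, $\|P_A(L,\cdot)-\mu\|\ge1-c(A)/2m_n$.

\subsection{Outline of the proof}
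If the spectrum were tempered, optimal mixing would follow as it does for Ramanujan graphs and complexes \cite{LP,LLP}. It is far from tempered. A Hecke eigenform has an Arthur parameter $\bigoplus_i\pi_i[d_i]$, and the failure of temperedness is measured by its \emph{depth} $d=\max_id_i$. The square of its eigenvalue under $P_A$ is at most about $c(A)^{-(1-d/n)}$. Hence we need to know that at most about $m_n^{1-d/n}$ forms have depth $d$. This is the density hypothesis of Sarnak and Xue \cite{SX}, for a family in which the level and weight are fixed and the group grows.

For a fixed group it is well known that density can replace temperedness \cite{GK}. Jana and Kamber \cite{JK} weigh eigenvalues against multiplicities one shape at a time, on average over the base point, and observe that bounds towards Ramanujan weaker by $1/2$ cost only $O(1/n)$ in the exponent. We use both points. Arthur's classification has been used to prove density in the level aspect, for instance in \cite{EGG}. The constants in these works depend on the group, and here that dependence is the whole problem.

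We count parameters one summand at a time. Chenevier and Renard \cite{CR} counted self-dual cusp forms of small rank by finding them on definite orthogonal groups. A summand of one of our parameters need not live on such a group, because of its dimension and of the signs in the multiplicity formula. We show that it always does after it is shortened and padded by at most seven dimensions. The mass formula in smaller rank then bounds the number of possible summands, with the correct constant.

For statements about \emph{every} lattice $L$ we also need to bound $\sum|f(L)|^2$ over the forms of large depth. These forms are detected by the poles of their standard $L$-functions. We write the sum of the $L$-functions as a series over rational isometries, apply the Cayley transform and Poisson summation, and find that each pole comes from skew matrices of small rank. Such matrices can be counted by a volume argument.

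\subsection{Generalizations and Open Problems}
We determine the diameter and the worst-case mixing time only up to a constant factor. We expect that Theorem~\ref{thm:main}(1) holds for every starting lattice, with the exponent $1+o(1)$, but we do not prove this. It would also be interesting to treat genera of determinant greater than one, for which ramified parameters have to be counted.

\subsection{Structure of the article}
Sections~\ref{sec:local} and~\ref{sec:global} contain the local and global preliminaries, and bound the eigenvalues in terms of the depth. Section~\ref{sec:density} proves the density theorem, and Section~\ref{sec:pointwise} its pointwise counterpart. The main theorems are deduced in Section~\ref{sec:proofs}.

\subsection{Notation}
All implied constants, and the constants $C,C_1,C_2,\dots$, are absolute. In particular they do not depend on $n$, $p$, $A$ or $L$. We write $e(x)=e^{2\pi ix}$.

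\section{Preliminaries - Local Theory}\label{sec:local}

\subsection{Basic Set-up}
Fix $L\in\calL_n$ and a prime $p$. The group $\SO(V\otimes\Q_p)$ is split, and $K=\SO(L\otimes\Z_p)$ is hyperspecial. Let $W$ be the Weyl group and $\rho=(r-1,\dots,1,0)$. For a dominant weight $\lambda_1\ge\dots\ge\lambda_{r-1}\ge|\lambda_r|$, let $E_\lambda$ be the irreducible representation of $\SO_n(\C)$ with highest weight $\lambda$. Let $\bar\lambda$ be $\lambda$ with the sign of $\lambda_r$ reversed.

Write $A=\bigoplus_{i\le r}\Z/a_i$ with $a_r\mid\dots\mid a_1$, and put $\lambda=\lambda(p)=(v_p(a_i))_i$. If $L'$ is an $A$-neighbor of $L$, then $L'\otimes\Z_p$ is spanned by the vectors $p^{-\lambda_i}e_i$ and $p^{\lambda_i}e_i'$ for some hyperbolic basis $e_i,e_i'$ of $L\otimes\Z_p$. These local lattices form one orbit under $\Or(L\otimes\Z_p)$. It consists of the $K$-orbits attached to $\lambda$ and $\bar\lambda$; see \cite[Chapter~4]{CL}.

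\subsection{Bounds on Spherical Functions}
Let $\deg\lambda$ be the number of cosets in the double coset attached to $\lambda$, and let $\sum_\xi s_\lambda(\xi)e^\xi$ be the Satake transform of its characteristic function. By \cite[\S\S3--4]{Gr}, the coefficients are $W$-invariant and satisfy
\[
0\le s_\lambda(\xi)\le p^{\langle\rho,\lambda\rangle}\dim E_\lambda(\xi),\qquad s_\lambda(\lambda)=p^{\langle\rho,\lambda\rangle},\qquad\deg\lambda=\sum_\xi s_\lambda(\xi)p^{\langle\rho,\xi\rangle},
\]
where $E_\lambda(\xi)$ is the weight space. (The upper bound holds because $p^{\langle\rho,\lambda\rangle}$ times the character of $E_\lambda$ is the transform for $\lambda$ plus a nonnegative combination of other transforms.) It follows that
\begin{equation}\label{eq:deg}
p^{2\langle\rho,\lambda\rangle}\le\deg\lambda\le p^{2\langle\rho,\lambda\rangle}\dim E_\lambda.
\end{equation}
For $\nu\in\R^r$ put
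\[
\eta_\lambda(\nu)=\frac1{\deg\lambda}\sum_\xi s_\lambda(\xi)p^{\langle\nu,\xi\rangle}.
\]
If a Satake parameter has absolute value $p^\nu$, then $\eta_\lambda(\nu)$ bounds the corresponding eigenvalue of the averaging operator attached to $\lambda$.

\begin{lemma}\label{lem:spherical}
Let $0\le\sigma\le1$. Suppose that, for each $k\le r$, the sum of the $k$ largest of the $|\nu_i|$ is at most $\sigma k(n-1-k)/2$. Then
\[
\eta_\lambda(\nu)\le\big(p^{-\langle\rho,\lambda\rangle}\dim E_\lambda\big)^{1-\sigma}.
\]
\end{lemma}

\begin{proof}
We have $\rho_1+\dots+\rho_k=k(n-1-k)/2$ and $\rho_r=0$. So the hypothesis says that $\nu$ lies in the convex hull of $W\sigma\rho$. The function $\eta_\lambda$ is $W$-invariant and log-convex, and $\eta_\lambda(\rho)=1$. Hence $\eta_\lambda(\nu)\le\eta_\lambda(\sigma\rho)\le\eta_\lambda(0)^{1-\sigma}$. Finally $\eta_\lambda(0)\le p^{-\langle\rho,\lambda\rangle}\dim E_\lambda$ by \eqref{eq:deg}.
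\end{proof}

\subsection{The Effective Size of a Hecke Operator}
Define
\[
B(A)=\prod_pp^{2\langle\rho,\lambda(p)\rangle}=\prod_{i\le r}a_i^{n-2i},\qquad D(A)=\prod_p\dim E_{\lambda(p)},\qquad H(A)=\frac{B(A)}{D(A)^2}.
\]

\begin{lemma}\label{lem:size}
We have
\[
|A|^{r-1}\le B(A)\le c(A)\le|A|\,B(A)D(A),\qquad D(A)\le\min\Big(3^n\prod_ia_i^{i+1},\ 5^n|A|^{\log_2n}\Big).
\]
Consequently $H(A)\ge125^{-n}\,c(A)^{1-10(\log n)/n}$.
\end{lemma}

\begin{proof}
The first inequality is Chebyshev's sum inequality. The bounds for $c(A)$ follow from \eqref{eq:deg}, as there are at most two $K$-orbits for each $p$ dividing $|A|$.

The representation $E_{\lambda(p)}$ occurs in $\bigotimes_i\Sym^{v_p(a_i)}\C^n$. The number $\prod_p\dim\Sym^{v_p(a)}\C^n$ is the coefficient of $a^{-u}$ in $\zeta(u)^n$, so it is at most $\zeta(u)^na^u$ for $u>1$. Thus $D(A)\le\prod_i\zeta(u_i)^na_i^{u_i}$ for any $u_i>1$. Take either $u_i=i+1$ or $u_i=\log_2n$, and use $\prod_{k\ge2}\zeta(k)<3$ and $\zeta(u)\le1+3\cdot2^{-u}$ for $u\ge2$. The last claim follows from $H(A)\ge c(A)/(|A|D(A)^3)$ and $|A|\le c(A)^{1/(r-1)}$.
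\end{proof}

Run the $p$-neighbor walk on $\calL_n$ for $t$ steps from $L$. The endpoint is an $A_t$-neighbor of $L$ for a random $p$-group $A_t$. By invariance under $\Or(L\otimes\Z_p)$ it is uniform given $A_t$, so
\begin{equation}\label{eq:mixture}
P_p^t=\sum_A\Pr(A_t=A)\,P_A.
\end{equation}

\begin{lemma}\label{lem:drift}
With probability at least $1-p^{-t}$ we have $H(A_t)\ge9^{-n}p^{t(n-38)}$.
\end{lemma}

\begin{proof}
The weights of $E_\lambda$ satisfy $\langle\rho,\xi\rangle\le\langle\rho,\lambda\rangle$, so $\eta_\lambda(\rho/2)\ge p^{-\langle\rho,\lambda\rangle/2}\eta_\lambda(\rho)$. Since the Satake transform is multiplicative,
\[
\mathbb E\,B(A_t)^{-1/4}\le\eta_{(1,0,\dots,0)}(\rho/2)^t\le\Big(2p^{1-r}\sum_{j=0}^{r-1}p^{j/2}\Big)^t\le\big(7p^{-(n-2)/4}\big)^t.
\]
By Markov's inequality, $B(A_t)\ge p^{t(n-18)}$ outside an event of probability $(7p^{-4})^t\le p^{-t}$. In that case $\prod_ia_i^{2i}=|A_t|^n/B(A_t)\le p^{18t}$, because $|A_t|\le p^t$. Lemma~\ref{lem:size} gives $D(A_t)\le3^np^{10t}$.
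\end{proof}

\section{Preliminaries - Global Theory}\label{sec:global}

\subsection{Automorphic Forms}
Let $N$ be any positive multiple of $8$, and let $Y_N$ be the set of classes in $\calL_N$ under the rational special orthogonal group. Then $\sum_{L\in Y_N}1/|\SO(L)|=2m_N$. By Minkowski's bound a finite subgroup of $\mathrm{GL}_N(\Z)$ has order at most $(2N)!$, so
\begin{equation}\label{eq:classes}
|Y_N|\le2m_N\,(2N)!.
\end{equation}
For a finite-dimensional unitary representation $U$ of $\SO_N(\R)$, let $\calM(U)$ be the space of equivariant maps $F\colon\calL_N\to U$, with squared norm $\sum_{L\in Y_N}|F(L)|^2/|\SO(L)|$. It has an orthonormal basis of Hecke eigenforms, and $\dim\calM(U)\le|Y_N|\dim U$.

The measure $\tilde\mu(L)=(2m_n|\SO(L)|)^{-1}$ on $Y_n$ projects to $\mu$. Fix an orthonormal basis $\calB$ of $L^2(Y_n,\tilde\mu)$ which consists of eigenforms and contains $1$. Let $\tilde P_A$ be the analogue of $P_A$ on $Y_n$, and let $t_A(f)$ be its eigenvalue on $f$. Then
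\begin{equation}\label{eq:kernel}
\frac{\tilde P_A(L,L')}{\tilde\mu(L')}-1=\sum_{f\in\calB,\ f\ne1}t_A(f)f(L)\overline{f(L')}.
\end{equation}

\subsection{Arthur Parameters}
Below, $\pi$ denotes a self-dual cuspidal automorphic representation of some $\PGL_m$ over $\Q$, unramified at every prime. We call $m$ its \emph{rank}. Its \emph{weights} are the $m$ eigenvalues of its infinitesimal character. For $d\ge1$, the \emph{eigenvalues} of the symbol $\pi[d]$ are the $md$ numbers $w+\frac{d-1}2-j$, where $w$ is a weight of $\pi$ and $0\le j<d$. We write $[d]$ when $\pi$ is the trivial character.

Let $\lambda_1\ge\dots\ge\lambda_{N/2}\ge0$ be integers, and put $w_j=\lambda_j+N/2-j$. A \emph{candidate} of weight $\lambda$ is a formal sum $\psi=\bigoplus_i\pi_i[d_i]$ whose eigenvalues, with multiplicity, are $\pm w_1,\dots,\pm w_{N/2}$. Thus its nonzero eigenvalues are simple, and $0$ occurs at most twice. Let $n_i$ be the rank of $\pi_i$, and set
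\[
\chi(i)=\begin{cases}(-1)^{n_id_i/4}&d_i\text{ even},\\(-1)^{\#\{j\text{ odd}\ :\ w_j\text{ is a weight of }\pi_i\}}&d_i\text{ odd}.\end{cases}
\]
We use the classification in the explicit form of \cite[Chapter~8, especially Theorem~8.5.8]{CL}; see also \cite[\S3]{Mu}.

\begin{prop}[Arthur \cite{Ar}, Ta\"ibi \cite{Ta}]\label{prop:arthur}
Let $N$ and $\lambda$ be as above.
\begin{enumerate}
\item In a candidate, $\pi_i$ is orthogonal with $n_i\not\equiv2\bmod4$ if $d_i$ is odd, and $\pi_i$ is symplectic if $d_i$ is even.
\item Each eigenform in $\calM(E_\lambda)$ or $\calM(E_{\bar\lambda})$ has a unique candidate of weight $\lambda$ as its \emph{parameter}. This means that its Satake eigenvalues at each $p$ are the numbers $\alpha p^{(d_i-1)/2-j}$, where $\alpha$ is a Satake eigenvalue of $\pi_i$ and $0\le j<d_i$.
\item A candidate is a parameter if and only if
\begin{equation}\label{eq:AMF}
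\chi(i)=\prod_{j\ne i}\varepsilon(\pi_i\times\pi_j)^{\min(d_i,d_j)}\qquad\text{whenever }4\mid n_id_i.
\end{equation}
In weight $0$ a parameter occurs at most twice, and exactly once if some $n_id_i$ is odd.
\end{enumerate}
\end{prop}

The root number $\varepsilon(\pi\times\pi')$ equals $1$ if $\pi,\pi'$ are both orthogonal or both symplectic \cite[Theorem~1.5.3]{Ar}. In level one it is the archimedean root number \cite[\S8.2]{CL}. For $\pi$ orthogonal of even rank and $\pi'$ symplectic this gives
\begin{equation}\label{eq:eps}
\varepsilon(\pi\times\pi')=(-1)^{\#\{(w,w')\,:\,w>w'>0\}},
\end{equation}
where $w$ and $w'$ run over the weights of $\pi$ and $\pi'$.

For odd $a\ge15$, let $\Delta_a$ denote the representation of $\PGL_2$ generated by some level one cuspidal eigenform of weight $a+1$. Its weights are $\pm a/2$. For $a\ge27$ there are at least two choices. The representation $\Sym^{2k}\Delta_a$ is cuspidal \cite{NT}, with weights $0,\pm a,\dots,\pm ka$. The product $\Delta_a\otimes\Delta_b$ of two distinct such representations is cuspidal of rank $4$ \cite{Ra}, with weights $\pm(a\pm b)/2$. Both are orthogonal.

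\subsection{Depth and Eigenvalues}
The \emph{depth} $d(f)$ of $f\in\calB$ is the largest $d_i$ in its parameter. If $d(f)>n/2$, then the corresponding summand is $[d(f)]$, and $d(f)$ is odd. The parameter $[n-1]\oplus[1]$ belongs only to $f=1$. Every other form has depth $n-3$ or depth at most $n-5$.

\begin{lemma}\label{lem:eigen}
Let $f\in\calB$ be nonconstant, and put $y=n-d(f)+2\ge5$. Then
\[
|t_A(f)|^2\le H(A)^{-y'/n},\qquad\text{where } y'=\max(y-6,1)\ge y/7.
\]
\end{lemma}

\begin{proof}
It is enough to verify the hypothesis of Lemma~\ref{lem:spherical} at each $p$, with $\sigma=1-y'/n$. Write $d=d(f)$. By Jacquet and Shalika \cite{JS}, the Satake eigenvalues of each $\pi_i$ satisfy $|\log_p|\alpha||<1/2$. So the $n$ numbers $\pm\nu_i$ lie within $1/2$ of the members of a union of strings $\frac{l-1}2,\dots,\frac{1-l}2$, whose lengths $l$ are at most $d$ and add up to $n$.

The top $ul$ members of a string of length $l$ have sum $l^2u(1-u)/2\le dl\,u(1-u)/2$. Since $u(1-u)$ is concave, for $k\le r$ the sum of the $k$ largest $|\nu_i|$ is at most
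\[
\frac dn\cdot\frac{k(n-k)}2+\frac k2\le\frac{d+2}{n-2}\cdot\frac{k(n-1-k)}2.
\]
If $d\le n-5$, then $\frac{d+2}{n-2}\le\frac{d+4}n=\sigma$, as required.

If $d=n-3$, the summands other than $[n-3]$ have the eigenvalues $0,\pm(r-1)$, so they have $d_i=1$. Hence the $|\nu_i|$ are $r-2,\dots,1$ and two numbers less than $1/2$. The $k$ largest have sum at most $k(n-1-k)/2-k/2$, which is at most $(1-1/n)k(n-1-k)/2$.
\end{proof}

\begin{remark}\label{rem:gap}
The candidate $\Sym^2\Delta_{r-1}\oplus[n-3]$ is a parameter of weight $0$, and its eigenvalue under $P_p$ is $\asymp1/p$. So the spectral gap cannot be improved.
\end{remark}

\section{The Density Theorem}\label{sec:density}

In this section we prove the following.

\begin{theorem}\label{thm:density}
There is a constant $C_1\ge1$ such that, for $1\le d<n$ and $y=n-d+2$,
\[
\#\{f\in\calB: d(f)=d\}\le\min\big((n^{C_1}R)^{y},\ n^{C_1y^2}\big).
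\]
\end{theorem}

By \eqref{eq:mass}, the first bound is $m_n^{1-d/n+O(1/n)}$.

Call $\pi$ \emph{relevant} if some $\pi[d]$ is a summand of the parameter of a form in $\calB$. For a relevant $\pi$ of rank $m$, put
\[
\pi^\flat=\pi[1],\ \ x(\pi)=m\quad(\pi\text{ orthogonal});\qquad\pi^\flat=\pi[2],\ \ x(\pi)=2m\quad(\pi\text{ symplectic}).
\]
The $x(\pi)$ eigenvalues of $\pi^\flat$ are among those of $\pi[d]$. So they are integers of absolute value less than $r$, and the nonzero ones are simple. The number $x(\pi)$ is odd or divisible by $4$.

\subsection{Padding a summand}

\begin{lemma}\label{lem:gap}
Let $\pi$ be relevant, with $x(\pi)\equiv4\bmod8$. There is an integer $w\ge0$ which is not an eigenvalue of $\pi^\flat$ and is exceeded by an odd number of weights of $\pi$.
\end{lemma}

\begin{proof}
Suppose there is none, and let $\pi[d]=\pi_i[d_i]$ be a summand of a parameter. We show that $\chi(i)=-1$ and that $\varepsilon(\pi\times\pi_j)=1$ for all $j\ne i$. This contradicts \eqref{eq:AMF}.

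Assume first that $\pi$ is orthogonal, so that $m\equiv4\bmod8$. Let its weights be $\pm v_k$, where $v_1>\dots>v_{m/2}\ge0$. Our assumption forces $v_{2k-1}=v_{2k}+1$ for all $k$. Each such pair occupies two consecutive places in the list $(w_j)$, so $\chi(i)=(-1)^{m/4}=-1$. Let $w'>0$ be a weight of a symplectic $\pi_j$. Then $w'+\frac12$ is an eigenvalue of $\pi_j[d_j]$, hence not of $\pi^\flat$. So $w'$ is exceeded by an even number of weights of $\pi$, and $\varepsilon(\pi\times\pi_j)=1$ by \eqref{eq:eps}.

Now assume that $\pi$ is symplectic, so that it has an odd number $m/2$ of positive weights. Since $w=0$ is not allowed, $0$ is an eigenvalue of $\pi[2]$. Thus $\pm\frac12$ are weights of $\pi$. The eigenvalue $1$ is simple, so $d=2$ and $\chi(i)=(-1)^{m/2}=-1$. No other summand has the eigenvalue $0$, so every orthogonal $\pi_j$ has rank divisible by $4$. It has an even number of positive weights, and by our assumption each of them exceeds an odd number of positive weights of $\pi$. Again $\varepsilon(\pi\times\pi_j)=1$.
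\end{proof}

\begin{lemma}\label{lem:pad}
Let $\pi$ be relevant, $x=x(\pi)$, and $N=8\lceil x/8\rceil$. There is a parameter in rank $N$ with at most three summands, one of which is $\pi^\flat$, and with $w_1\le4n$ and $w_4<r$.
\end{lemma}

\begin{proof}
If $8\mid x$, take $\pi^\flat$ itself. It has $\chi=(-1)^{x/4}=1$.

If $x$ is odd, take $\pi\oplus\Sym^{N-x-1}\Delta_{n+1}$, where $N-x-1\in\{0,2,4,6\}$. This is a candidate with two summands of odd rank, so \eqref{eq:AMF} imposes no condition.

If $x\equiv4\bmod8$, let $w<r$ be given by Lemma~\ref{lem:gap}. Let $\tau=\Delta_{2n+1+2w}\otimes\Delta_{2n+1}$, with distinct factors. Its weights are $\pm w$ and $\pm(2n+1+w)$, so $\pi^\flat\oplus\tau$ is a candidate, and $w_1=2n+1+w$.

Suppose that $\pi$ is orthogonal. Then $w$ has an odd place in the list $(w_j)$. So $\tau$ takes two of the $N/4$ odd places, and both signs $\chi$ are equal to $1=\varepsilon(\pi\times\tau)$.

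Suppose that $\pi$ is symplectic. Then $w$ has an even place, so $\tau$ has sign $-1$. The sign of $\pi[2]$ is $(-1)^{m/2}=-1$. Moreover $w_1$ exceeds an odd number of positive weights of $\pi$ and $w$ exceeds an even number, so $\varepsilon(\pi\times\tau)=-1$. In both cases \eqref{eq:AMF} holds.
\end{proof}

\subsection{Counting parameters}

\begin{lemma}\label{lem:summands}
The number $\Pi(x)$ of relevant $\pi$ with $x(\pi)=x$ satisfies
\[
\Pi(x)\le R^x\,n^{O(x)}\qquad\text{and}\qquad\Pi(x)\le n^{O(x^2)}.
\]
\end{lemma}

\begin{proof}
Let $N=8\lceil x/8\rceil\le n$ and $h=(n-N)/2+3$. By Lemma~\ref{lem:pad} and Proposition~\ref{prop:arthur},
\[
\Pi(x)\le6\,|Y_N|\sum_\lambda\dim E_\lambda,
\]
where $\lambda$ runs over the nonnegative dominant weights of $\SO_N$ with $\lambda_1\le4n$ and $\lambda_4\le h$. There are $n^{O(N)}$ of them, and $\dim E_\lambda\le n^{O(N^2)}$ by Weyl's formula. With \eqref{eq:mass} and \eqref{eq:classes} this proves the second bound.

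For the first, write $\lambda=\lambda'+\lambda''$ with $\lambda_j'=\min(\lambda_j,h)$. Then $\dim E_\lambda\le\dim E_{\lambda'}\dim E_{\lambda''}$. The representations $E_{\lambda'}$ are pairwise distinct constituents of $(\Lambda^*\C^N)^{\otimes h}$, so their dimensions add up to at most $2^{Nh}$. The weight $\lambda''$ has at most three nonzero entries, each at most $4n$, so the dimensions of the $E_{\lambda''}$ add up to $n^{O(N)}$. We have $N^2=x^2+O(x)$ and $N(n-N)\le8x(n-x)$. Putting $\ell=\log(n/c_0)$, we get from \eqref{eq:mass} and \eqref{eq:classes} that
\[
\log\Pi(x)\le\frac{x^2\ell}4+3x(n-x)+O(x\log n).
\]
When $\ell\ge12$, the first two terms add up to at most $xn\ell/4=x\log R$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
Let $\bigoplus_i\pi_i[d_i]$ be the parameter of a form of depth $d$, and put $x_i=x(\pi_i)$. Then $n_id_i-x_i\ge\max(d_i-2,0)$, so $\sum_ix_i\le y$. In particular there are at most $y$ summands, and $n^{O(y)}$ choices for the list of pairs $(x_i,d_i)$. Each list accounts for at most $\prod_i\Pi(x_i)$ parameters, and each parameter for at most two forms. Now apply Lemma~\ref{lem:summands}.
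\end{proof}

\section{A Pointwise Density Estimate}\label{sec:pointwise}

This section is needed only for Theorem~\ref{thm:main}(2) and Theorem~\ref{thm:graph}(3).

\begin{prop}\label{prop:pointwise}
There is a constant $C_3$ such that, for every $L\in Y_n$ and $1\le d<n$,
\[
\sum_{f\in\calB,\ d(f)=d}|f(L)|^2\le n^{C_3n(n-d)}.
\]
\end{prop}

The sum over all of $\calB$ equals $1/\tilde\mu(L)\le n^{n^2}$. So we may assume that $d=n-1-2g$ with $1\le g\le n/8$. Fix $L\in\calL_n$, put $\iota(\gamma)=[L:L\cap\gamma L]$, and define for large $\Re s$
\[
Z(s)=\prod_{j=0}^{r-1}\zeta(2s-2j)\sum_{\gamma\in\SO(V)}\det(1-\gamma)^n\,\iota(\gamma)^{-s}.
\]
This is a value of a Siegel Eisenstein series on $\SO(n,n)$. We compute its residue at $s=n-1-g$ in two ways.

\subsection{The spectral side}
Let $U=(\Lambda^*\C^n)^{\otimes n}$, whose character is $\det(1+\gamma)^n$. Decompose $U$ into irreducible representations, and choose accordingly an orthonormal basis of eigenforms $F$ of $\calM(U)$. For $0\le g\le n/8$, let $\omega_g$ be the sum of $|F(L)|^2$ over those $F$ whose parameter contains $[n-1-2g]$. Put $\omega_{-1}=\omega_{-2}=0$.

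Let $u_0\ge1$ be the multiplicity of the trivial representation in $U$. Then $\omega_0=u_0/2m_n$, because $[n-1]\oplus[1]$ has weight $0$. Keeping only the forms of weight $0$ in $\omega_g$, we find
\begin{equation}\label{eq:omega}
\sum_{f\in\calB,\ d(f)=n-1-2g}|f(L)|^2\le\omega_g/\omega_0.
\end{equation}

\begin{lemma}\label{lem:specside}
Let $\kappa=\prod_{k\ge2}\zeta(k)$. Uniformly for $0\le g\le n/8$,
\[
\Res_{s=n-1-g}Z(s)=(\kappa+o(1))\,\omega_g+O(\omega_{g-1}+\omega_{g-2}).
\]
\end{lemma}

\begin{proof}
For $v\in U$, the functional $F\mapsto\langle F(L),v\rangle$ is represented by the form $L'\mapsto\sum_{\gamma L=L'}\gamma v$. Let $T_A(F)$ be the eigenvalue of summation over $A$-neighbors. Summing over an orthonormal basis of $U$, we get
\[
\sum_FT_A(F)|F(L)|^2=\sum_{\gamma\,:\,L/(L\cap\gamma L)\cong A}\det(1+\gamma)^n.
\]
The unramified computation of the doubling method \cite[Part~A]{GPR} states that
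\[
\prod_{j=0}^{r-1}\zeta(2s-2j)\sum_AT_A(F)|A|^{-s}=L(s-r+1,F),
\]
where $L(u,F)=\prod_i\prod_{j<d_i}L(u+\frac{d_i-1}2-j,\pi_i)$ is the standard $L$-function. Replacing $\gamma$ by $-\gamma$, we obtain
\[
Z(s)=\sum_F|F(L)|^2\,L(s-r+1,F).
\]
The function $L(u,\pi_i)$ is entire unless $\pi_i$ is trivial. So $L(u,F)$ can have a pole at $u=r-g$ only if the parameter contains $[n-1-2g']$ for some $g'\le g$. At $u=r-g$ this summand contributes $\zeta$ at the integers from $1-(g-g')$ to $n-1-g-g'$. The residue of this product is $\kappa+o(1)$ if $g'=g$, and is bounded if $g-g'\in\{1,2\}$. It vanishes if $g-g'\ge3$, since $\zeta(-2)=0$.

The other summands give an Euler product of degree at most $n$, with Satake eigenvalues bounded by $p^{g+1/2}$. Since $r-2g\ge n/4$, it converges absolutely at $u=r-g$ and equals $1+o(1)$.
\end{proof}

\subsection{The Cayley transform}
Let $\fa$ be the lattice of skew-adjoint endomorphisms of $L$, with inner product $\langle S,T\rangle=-\frac12\operatorname{tr}(ST)$ and norm $|T|$. Since $L$ is unimodular, $\fa\cong\Lambda^2L$ is unimodular. For $S\in\fa\otimes\Q$ define $q(S)\ge1$ by
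\[
q(S)^2=[L:\{x\in L:Sx\in L\}].
\]
It depends only on $S$ modulo $\fa$.

Since $L$ is even, it has an endomorphism $\beta$ with $\beta+\beta^*=1$. The map $\gamma\mapsto S=(1-\gamma)^{-1}-\beta$ is a bijection from $\{\gamma\in\SO(V):\det(1-\gamma)\ne0\}$ onto $\fa\otimes\Q$. We have $\{x\in L:Sx\in L\}=(1-\gamma)(L\cap\gamma^{-1}L)$, and hence $q(S)^2=\det(1-\gamma)\iota(\gamma)$. Put
\[
\phi_s(S)=\det(\beta+S)^{-n-s},\qquad\alpha(T,z)=\sum_{S\in(\fa\otimes\Q)/\fa}q(S)^{-z}e(\langle S,T\rangle).
\]
Then $\det(1-\gamma)^n\iota(\gamma)^{-s}=q(S)^{-2s}\phi_s(S)$. For large $\Re s$, Poisson summation on each coset of $\fa$ gives
\begin{equation}\label{eq:poisson}
Z(s)=\prod_{j=0}^{r-1}\zeta(2s-2j)\sum_{T\in\fa}\alpha(T,2s)\,\hat\phi_s(T).
\end{equation}

\begin{lemma}\label{lem:arch}
The integral $I(\sigma)=\hat\phi_\sigma(0)$ is finite and nondecreasing for $\sigma\ge0$. If $T$ has rank $2h$ and $\Re s\ge0$, then
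\[
|\hat\phi_s(T)|\le4^{h|n+s|}e^{-|T|}I(\Re s).
\]
\end{lemma}

\begin{proof}
In Cayley coordinates the Haar measure of $\SO_n(\R)$ is a multiple of $\det(\beta+S)^{1-n}dS$. So $I(\sigma)$ is a fixed multiple of $\int\det(1-\gamma)^{\sigma+1}d\gamma$. We have $\det(1-\gamma)\ge0$ and $\int\det(1-\gamma)\,d\gamma=2$, so the first claim follows from H\"older's inequality.

For $T\ne0$, move the contour in $\hat\phi_s(T)=\int\phi_s(S)e(-\langle S,T\rangle)\,dS$ from $S$ to $S-iT/4|T|$. This produces the factor $e^{-\pi|T|/2}$. Since $\beta+S-\frac12$ is skew, $(\beta+S)^{-1}T/4|T|$ has operator norm at most $\frac12$, and its rank is $2h$. So the determinant does not vanish during the shift, and its logarithm changes by at most $2h\log2$ in absolute value.
\end{proof}

\subsection{The Siegel series}
Let $T\in\fa$ have rank $2h$. Then $T\in\Lambda^2M$, where $M=L\cap TV$ has rank $2h$. Let $\pf(T)\ge1$ be the absolute value of the Pfaffian of $T$ in a basis of $M$. Since $M$ has covolume at least $1$, we have $\pf(T)\le(1+|T|)^h$. The series $\alpha(T,z)$ is classical (see \cite{HS}). We derive the formula we need, in order to have uniformity in $n$.

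\begin{lemma}\label{lem:siegel}
There is an entire function $Q(T,z)$, with $Q(0,z)=1$ and $|Q(T,z)|\le\pf(T)^{O(h+|z-2n|)}$, such that
\[
\alpha(T,z)\prod_{j=0}^{r-1}\zeta(z-2j)=Q(T,z)\prod_{\substack{n-1\le a\le2n-2h-3\\a\text{ odd}}}\zeta(z-a).
\]
\end{lemma}

\begin{proof}
The series is an Euler product. Let $\alpha_k(T,z)$ be the factor at $p$, for alternating matrices of size $k$. It is a power series in $p^{-z}$, so it suffices to compute it for large even $z=2m$. Locally, $q(S)^{-2}$ is the average of the additive character at $\langle Sx,y\rangle$ over $x,y\in\Z_p^k$. By Fourier inversion, $\alpha_k(T,2m)$ is therefore the density at $T$ of $XJX^t$, where $X$ is a Haar random $k\times2m$ matrix over $\Z_p$ and $J$ is the standard symplectic form.

Suppose that the last row and column of $T$ vanish. The last row of $X$ has valuation $v$ with probability $(1-p^{-z})p^{-vz}$. The condition that the other rows are orthogonal to it has density $p^{v(k-1)}$, and they are then uniform in a unimodular symplectic quotient of rank $2m-2$. Hence
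\begin{equation}\label{eq:reduce}
\alpha_k(T'\oplus0,z)=\frac{1-p^{-z}}{1-p^{k-1-z}}\,\alpha_{k-1}(T',z-2).
\end{equation}

Now view $T$ as a nonsingular element of $\Lambda^2M_p$, where $M_p=M\otimes\Z_p$. Sort $X$ by the lattice $M'\subset M_p$ spanned by its columns, so that $T\in\Lambda^2M'$. Passing to a basis of $M'$ contributes the factor $[M_p:M']^{2h-1-z}$. In that basis $X$ has full rank modulo $p$, so by Hensel's lemma its density can be counted modulo $p$. Let $2h'$ be the rank of $T$ modulo $p\Lambda^2M'$. We must choose $h'$ hyperbolic pairs in $\mathbb F_p^{2m}$, and then $2h-2h'$ independent, mutually orthogonal vectors in their orthogonal complement. This gives
\begin{equation}\label{eq:nonsing}
\alpha_{2h}(T,z)=\sum_{M'}[M_p:M']^{2h-1-z}\prod_{i=0}^{2h-h'-1}(1-p^{2i-z}).
\end{equation}

Apply \eqref{eq:reduce} $n-2h$ times, and then \eqref{eq:nonsing} at $z'=z-2n+4h$. We obtain
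\[
\alpha_n(T,z)=\frac{\prod_{i=0}^{n-h-1}(1-p^{2i-z})}{\prod_{a=n-1}^{2n-2h-2}(1-p^{a-z})}\,Q_p,\qquad Q_p=\sum_{M'}[M_p:M']^{2h-1-z'}\prod_{i=h}^{2h-h'-1}(1-p^{2i-z'}).
\]
The factors with $a$ even cancel those with $i\ge r$. This proves the formula, with $Q=\prod_pQ_p$.

Let $p^v$ be the $p$-part of $\pf(T)$. The index of $M'$ divides $p^v$, so there are at most $p^{v(2h+1)}$ lattices $M'$. The product in $Q_p$ has $h-h'\le v$ factors. Hence $|Q_p|\le p^{v\cdot O(h+|z'|)}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pointwise}]
Group the terms of \eqref{eq:poisson} by the rank $2h$ of $T$. By Lemmas~\ref{lem:arch} and~\ref{lem:siegel}, each group is a product of zeta functions times a series which converges locally uniformly for $\Re s>0$.

At $s=n-1-g$, the arguments of the zeta functions are the odd integers from $1-2(g-h)$ to $n-1-2g$. So there is no pole if $h>g$. If $h\le g$, the product has a simple pole, with residue at most $n^{O(g^2+1)}$ because $|\zeta(1-2i)|\le(2i)!$.

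For $g=0$ only $T=0$ contributes, and Lemma~\ref{lem:specside} gives $\omega_0\asymp I(n-1)$. For $1\le g\le n/8$ it follows that
\[
\Big|\Res_{s=n-1-g}Z(s)\Big|\le n^{O(gn)}\,\omega_0\sum_{T\in\fa,\ \operatorname{rank}T\le2g}(1+|T|)^{O(g^2)}e^{-|T|}.
\]
Let $k\ge1$. A real skew matrix of rank at most $2g$ and norm at most $k$ has the form $\sum_{i\le g}x_i\wedge y_i$, where $(x_i,y_i)_i$ lies in the ball of radius $\sqrt{2kn}$ in $\R^{2gn}$. This parametrization has Lipschitz constant $O(\sqrt{kn})$. So these matrices are covered by $(Ckn)^{2gn}$ sets of diameter less than $1$. Each set contains at most one point of the integral lattice $\fa$. The sum above is therefore at most $\sum_{k\ge1}(Ckn)^{O(gn)}e^{-k}\le n^{O(gn)}$.

Lemma~\ref{lem:specside} now gives $\omega_g\ll n^{O(gn)}\omega_0+\omega_{g-1}+\omega_{g-2}$. By induction $\omega_g\le n^{O(gn)}\omega_0$, and \eqref{eq:omega} completes the proof.
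\end{proof}

\section{Proof of Theorems~\ref{thm:main}, \ref{thm:graph} and~\ref{thm:den}}\label{sec:proofs}

\subsection{Applying the spectral decomposition}

\begin{prop}\label{prop:mix}
There are constants $C_2$ and $C_4$ with the following properties.
\begin{enumerate}
\item If $H(A)\ge(n^{C_2}R)^n$, then $\sum_L\mu(L)\|P_A(L,\cdot)-\mu\|\le n^{-n/30}$.
\item If $H(A)\ge n^{C_4n^2}$, then $|P_A(L,L')/\mu(L')-1|\le n^{-n}$ for all $L,L'$.
\end{enumerate}
\end{prop}

\begin{proof}
Both statements descend from $Y_n$ to $X_n$, so we work on $Y_n$.

(1) By \eqref{eq:kernel} and the Cauchy--Schwarz inequality, the square of the average is at most $\sum_{f\ne1}|t_A(f)|^2$. Take $C_2=211C_1$. Consider the forms with a given value $y\ge5$ of $n-d(f)+2$, and use Lemma~\ref{lem:eigen}.

If $y\le n/70C_1$, we use the second bound of Theorem~\ref{thm:density}. Since $R\ge n^{n/5}$, the contribution is at most
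\[
n^{C_1y^2}R^{-y/7}\le n^{-yn/70}\le n^{-n/14}.
\]
If $y>n/70C_1$, we use the first bound. The contribution is at most
\[
(n^{C_1}R)^y(n^{C_2}R)^{6-y}=R^6\,n^{6C_2-210C_1y}\le n^{-n}.
\]
There are at most $n$ values of $y$, so the total is at most $n^{-n/15}$.

(2) Take $C_4=14(C_3+1)$. By Lemma~\ref{lem:eigen}, Proposition~\ref{prop:pointwise} and the Cauchy--Schwarz inequality, the right side of \eqref{eq:kernel} is bounded in absolute value by
\[
\sum_{y\ge5}H(A)^{-y/14n}\,n^{C_3ny}\le\sum_{y\ge5}n^{-ny}\le n^{-n}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Under the hypothesis of (1), Lemma~\ref{lem:size} gives $H(A)\ge125^{-n}m_n^{1+(\log n)/n}$. By \eqref{eq:mass} this exceeds $(n^{C_2}R)^n$ for large $n$. Under the hypothesis of (2), with $C$ large, it gives $H(A)\ge c(A)^{1/2}\ge n^{C_4n^2}$. In both cases Proposition~\ref{prop:mix} applies.
\end{proof}

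\subsection{The neighbor graph}

\begin{proof}[Proof of Theorem~\ref{thm:graph}]
Note that $p^{t_\pm}=n^{\pm C}R$. A lattice has $1+p+\dots+p^{n-2}+p^{r-1}\le p^n$ neighbors, so a ball of radius $t$ contains at most $2p^{tn}$ classes. If $t\le t_-$ and $C$ is large, then by \eqref{eq:mass} and \eqref{eq:count} the ball has measure at most $n^{-n}$. This proves the lower bounds in (1), (2) and (3). It also shows that $K_n(p)$ is not complete when $t_-\ge1$.

Let $t\ge t_+$. By Lemma~\ref{lem:drift}, outside an event of probability $p^{-t}\le R^{-1}$ we have
\[
H(A_t)\ge9^{-n}(n^CR)^{n-38}\ge(n^{C_2}R)^n,
\]
provided that $C$ is large. Here we used $R^{38}\le n^{10n}$. The upper bound in (1) follows from \eqref{eq:mixture} and Proposition~\ref{prop:mix}(1). The ball of radius $t$ around $L$ has measure at least $1-\|P_p^t(L,\cdot)-\mu\|$, so (2) follows by taking $t=\lceil t_+\rceil$.

Finally let $t=\lceil Cn\log_pn\rceil$. For large $C$, Lemma~\ref{lem:drift} gives $H(A_t)\ge n^{C_4n^2}$ with probability at least $1-n^{-n}$. By \eqref{eq:mixture} and Proposition~\ref{prop:mix}(2),
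\[
P_p^t(L,L')\ge(1-2n^{-n})\,\mu(L')\qquad\text{for all }L,L'.
\]
So the diameter and the worst-case mixing time are at most $t$. If $p\ge n^{Cn}$, then $t=1$ and the graph is complete.
\end{proof}

\subsection{Denominators}

\begin{proof}[Proof of Theorem~\ref{thm:den}]
We have $\den(L,L')\le q$ exactly when $L'$ is isometric to an $A$-neighbor of $L$ for some $A$ with $a_1\le q$. Let $q\le n$. There are at most $q^r$ such groups. By Lemma~\ref{lem:size} they satisfy $|A|D(A)\le\exp(O(n\log^2n))$. Also $B(A)\le q^{r(r-1)}$, with equality for $A=(\Z/q)^r$. Note that
\[
q^{r(r-1)}=(c_0q/n)^{r(r-1)}\,R^n\,n^{O(n)}.
\]
Take $q=\lceil n/c_0+C\log^2n\rceil$ with $C$ large. Then $H((\Z/q)^r)\ge(n^{C_2}R)^n$. By Proposition~\ref{prop:mix}(1), $\den(L,L')\le q$ with probability at least $1-n^{-n/30}$.

Now take $q=\lfloor n/c_0-C\log^2n\rfloor$. The sum of $c(A)$ over the groups with $a_1\le q$ is at most $n^{-n}m_n$. By \eqref{eq:count}, $\den(L,L')\le q$ with probability at most $n^{-n}$.
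\end{proof}

\end{document}
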